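\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\f}{\mathrm{f}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\1}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Maximum of the discrete Gaussian and solid-on-solid surfaces\\ at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the leading order of the maximum of the two-dimensional integer-valued Gaussian free field throughout its rough phase, including the roughening point. In a box of size $N$, the maximum divided by $\log N$ converges in probability to $\sqrt{2\sigma^2/\pi}$, where $\sigma^2$ is the effective temperature. The proof covers every convex potential whose Boltzmann weight is a Gaussian mixture. For the solid-on-solid model at any inverse temperature $\beta$, the limit is $\frac1{2\beta}+\frac{\beta\sigma^2}{\pi}$, which always exceeds the free field value. We also compute the exponents for the number of thick points. The method adapts Lambert's analysis of the Ginibre characteristic polynomial, which rests on exponential moments of mesoscopic regularizations. Here these moments are obtained from correlation inequalities, reflection positivity and a planar crossing estimate.
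\end{abstract}

\section{Introduction and main results}

Integer-valued height functions are the standard models for the surface of a crystal. Given a potential $V:\Z\to\R$ and a finite set $\Omega\subset\Z^2$, one considers the measure
\[
\P_\Omega[h]\ \propto\ \exp\Big(-\sum_{\{x,y\}:\,|x-y|=1}V\big(h(x)-h(y)\big)\Big)
\]
on functions $h:\Z^2\to\Z$ which vanish outside $\Omega$. We write $\P_N$ when $\Omega=\Lambda_N:=[-N,N]^2\cap\Z^2$. Throughout, we assume that
\begin{equation}\label{ass}
V\text{ is convex}\qquad\text{and}\qquad e^{-V(n)}=\int e^{-Jn^2/2}\mu(dJ)
\end{equation}
for a probability measure $\mu$ on $(0,\infty)$. We set $\lambda:=\lim_{n\to+\infty}V(n)/n\in(0,\infty]$.

This class contains $V(n)=\beta|n|^p$ for all $\beta>0$ and $1\le p\le2$. The case $p=2$ is the \emph{discrete Gaussian model}, or integer-valued Gaussian free field, and $p=1$ is the \emph{solid-on-solid} (SOS) model. The class also contains the dual of the XY model, $e^{-V(n)}=I_n(\beta)/I_0(\beta)$; see \cite{AHPS}. Among these examples, $\lambda$ is finite only for the SOS model, where $\lambda=\beta$.

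These models have a roughening transition. The variance of $h(0)$ stays bounded at low temperature, and Fr\"ohlich--Spencer \cite{FS} proved that it grows logarithmically at high temperature. In the rough phase, $h$ should resemble a Gaussian free field (GFF), but at a temperature which is renormalized by the integer constraint. To define this parameter, let $\P^\f_N$ be the \emph{free} measure on $\Lambda_N$: only the edges inside $\Lambda_N$ are kept and heights are taken modulo constants. If $H^{\rm left}$ and $H^{\rm right}$ are the averages of $h$ over the two vertical sides of $\Lambda_N$, the \emph{effective temperature} is
\begin{equation}\label{sigma}
\sigma^2:=\lim_{N\to\infty}\E^\f_N\big[(H^{\rm right}-H^{\rm left})^2\big],\qquad\text{and we let }\ v:=\frac{\sigma^2}{2\pi}.
\end{equation}
The limit exists by Lemma~\ref{lem:sigma}. Theorem~\ref{thm:1pt} below gives a second description: $v=\lim\E_N[h(0)^2]/\log N$.

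The maximum of the real-valued lattice GFF with this variance is $\sqrt{2\sigma^2/\pi}\,\log N$ to first order \cite{BDG}. It is natural to predict the same for $h$. Our main result gives the exact constant, and so decides when this prediction holds.

\begin{theorem}\label{thm:max}
Assume \eqref{ass} and let
\[
m_*:=\inf_{0<\gamma<4\lambda}\Big\{\frac2\gamma+\frac{\gamma v}{2}\Big\}.
\]
For any $\epsilon>0$,
\[
\lim_{N\to\infty}\P_N\Big[(m_*-\epsilon)\log N\le\max_{\Lambda_N}h\le(m_*+\epsilon)\log N\Big]=1 .
\]
\end{theorem}

\begin{corollary}\label{cor:SOS}
If $\lambda=\infty$, in particular for the discrete Gaussian model, then $m_*=\sqrt{2\sigma^2/\pi}$. For the SOS model and every $\beta>0$,
\[
m_*=\frac1{2\beta}+\frac{\beta\sigma^2}{\pi}\ >\ \sqrt{\frac{2\sigma^2}{\pi}} .
\]
\end{corollary}

In the SOS case, the highest points that we construct are spikes of logarithmic height at a single site, standing on top of Gaussian peaks.

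\subsection{Comments on Theorem~\ref{thm:max} and further results}

For real-valued surfaces, the law of large numbers for the maximum is due to Bolthausen--Deuschel--Giacomin \cite{BDG} in the Gaussian case and to Belius--Wu \cite{BW} for uniformly convex potentials. In the Gaussian case, the recentered maximum converges in law \cite{BDZ}.

For integer-valued surfaces on $\Z^2$, sharp results were known, to our knowledge, only at low temperature. There the maximum is of order $\sqrt{\log N\log\log N}$ for the discrete Gaussian model \cite{LMS}, and it is asymptotic to $\frac1{2\beta}\log N$ for the SOS model \cite{CLMST}. At high temperature, Wirth \cite{Wirth} showed that the discrete Gaussian maximum has order $\log N$. Garban--Sep\'ulveda \cite{GS} bounded it above by a constant times $\log N$ which is strictly smaller than that of the GFF at the same bare temperature. These bounds do not match. Biskup--Huang \cite{BH} obtained the limit law on a hierarchical lattice and noted the lack of sharp asymptotics in the rough phase on $\Z^2$. Theorem~\ref{thm:max} settles the leading order at all temperatures. We do not address the lower order terms.

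Our proof also counts the \emph{thick points} $\T_N^\theta:=\{x\in\Lambda_N:h(x)\ge\theta\log N\}$. For the GFF, this was done by Daviaud \cite{Dav}.

\begin{theorem}\label{thm:TP}
Let $I(\theta):=\sup_{0\le\gamma<4\lambda}\{\gamma\theta-\gamma^2v/2\}$. For any $0<\theta<m_*$ and $\epsilon>0$,
\[
\lim_{N\to\infty}\P_N\Big[N^{2-I(\theta)-\epsilon}\le|\T_N^\theta|\le N^{2-I(\theta)+\epsilon}\Big]=1 .
\]
\end{theorem}

The function $I$ is the Gaussian parabola $\theta^2/2v$ up to $\theta=4\lambda v$, and it is affine beyond that point. It is the Legendre transform of the exponent in the next result.

\begin{theorem}\label{thm:1pt}
As $N\to\infty$, we have $\E_N[h(0)^2]=(v+o(1))\log N$ and, for any $|\gamma|<4\lambda$,
\[
\E_N\big[e^{\gamma h(0)}\big]=N^{\gamma^2v/2+o(1)} .
\]
\end{theorem}

For all the examples listed above, Lammers \cite{Lammers} proved that $\E_N[h(0)^2]$ is either bounded or at least $c\log N$, and that the second alternative holds at the transition. Hence $\sigma^2>0$ exactly in the rough phase.

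For the discrete Gaussian model at high temperature, Bauerschmidt--Park--Rodriguez \cite{BPR} proved convergence to the GFF, and Park \cite{Park} proved central limit theorems for pointwise observables. The recent preprint \cite{OAI} extends the GFF limit to the whole rough phase. Its coefficient $a(k)$ equals $4\pi^2\sigma^2$ by definition, and it is stated there that this coefficient is $8\pi$ at the roughening point. Granting that statement, Theorem~\ref{thm:max} shows that the limit of $\max h/\log N$ jumps from $0$ to exactly $2/\pi$ at the transition. Such limit theorems describe typical fluctuations, whereas the maximum depends on events of polynomially small probability. None of them is used in our proofs.

Our strategy comes from Lambert's work \cite{Lambert} on the Ginibre characteristic polynomial. The idea there is to test the field against differences of two regularized logarithms, which have compact support, and to prove that the joint exponential moments of these statistics are Gaussian. The lower bound for the maximum and the size of the sets of thick points then follow from the truncation argument behind multiplicative chaos \cite{Ber,LOS}.

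In \cite{Lambert}, the moments come from the determinantal structure and have relative error $o(1)$. We have no such structure. We obtain upper bounds for joint moments and a lower bound for one-point moments, both up to factors $N^{o(1)}$. This is enough if one truncates at finitely many scales, as in \cite{Kistler}, and uses many conditionally independent boxes, as in \cite{BDG}.

The main difficulty is to get the same constant in the upper and lower bounds. We rely on the lattice Gaussian inequalities of Regev--Stephens-Davidowitz \cite{RSD}, which were applied to height functions and to Gaussian mixtures in \cite{AHPS}; see also \cite{FP}. The definition \eqref{sigma}, and the idea of folding test functions which saturate a variance bound on free rectangles, appear for the discrete Gaussian model in \cite{OAI}. We need a version which is uniform in the ratio between the size of the box and the scale of the test function, and which holds for Gaussian mixtures. We then pass from free to zero boundary conditions by a one-arm estimate.

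\subsection{Outline of the article}

The lower bound is proved in Section~\ref{sect:LB} and the upper bound in Section~\ref{sect:UB}. Section~\ref{sect:TP} completes the proofs of the results above. These sections use Lemma~\ref{lem:comp} and Proposition~\ref{prop:exp}, proved in Section~\ref{sect:gauss}, and Proposition~\ref{prop:var}, proved in Section~\ref{sect:var}. Constants $c,C>0$ may depend on $V$ and on fixed parameters, but not on $N$. ``With high probability'' means with probability tending to $1$ as $N\to\infty$.

\section{Proof of the lower bound}\label{sect:LB}

This section is devoted to the following statement.

\begin{proposition}\label{prop:LB}
For any $0<\theta<m_*$ and $\epsilon>0$, we have $|\T_N^\theta|\ge N^{2-I(\theta)-\epsilon}$ with high probability.
\end{proposition}

The function $I$ is convex, $I(0)=0$, and $I(m_*)\le2$ by the definition of $m_*$. Thus $I(\theta)<2$ in this range.

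\subsection{Gaussian bounds}

An \emph{edge field} is a function $a=(a_1,a_2):\Z^2\to\R^2$, where $a_i(x)$ is attached to the edge from $x$ to $x+e_i$. An example is $\nabla_ih(x)=h(x+e_i)-h(x)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $\ell^2$ product and norm on edges.

Let $U$ be a finite set of edges and $W$ a linear subspace of $\R^U$. Let $\P_W$ be the law of the pair $(\eta,J)\in(W\cap\Z^U)\times(0,\infty)^U$ with weight
\[
\prod_{e\in U}e^{-J_e\eta_e^2/2}\mu(dJ_e),
\]
and let $\P_{W,J}$ be the law of $\eta$ given $J$. We use two choices of $W$.
\begin{itemize}
\item Suppose that $U$ contains all edges touching $\Omega$ and that $W$ consists of the gradients of real functions supported in $\Omega$. Then $\eta$ is distributed as $\nabla h$ under $\P_\Omega$. We keep the notation $\P_\Omega$ for the joint law of $(h,J)$, and we write $\P_{\Omega,J}$ for the conditional law.
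\item If $W$ consists of the restrictions to $U$ of all gradients, we obtain the free measure $\P_U^\f$.
\end{itemize}

\begin{lemma}\label{lem:comp}
Let $a\in\R^U$ and $X=\langle a,\eta\rangle$.
\begin{enumerate}
\item[(i)] Under any exponential tilt of $\P_{W,J}$ by a linear function of $\eta$, the variance of $X$ is at least $\E_{W,J}[X^2]$.
\item[(ii)] $\E_{W,J}[e^X]$ and $\E_{W,J}[X^2]$ are non-increasing in $J$ and non-decreasing in $W$.
\item[(iii)] If $W'\subset W$, then $J$ is stochastically larger under $\P_{W'}$ than under $\P_W$. Moreover, $\E_{W'}[e^X]\le\E_W[e^X]$ and $\E_{W'}[X^2]\le\E_W[X^2]$.
\item[(iv)] $\E_W[X^4]\le C\|a\|^4$, where $C$ depends only on $V$.
\end{enumerate}
\end{lemma}

We also use two standard consequences of the convexity of $V$ \cite{Preston,Sheffield}. Given the heights on a nonempty set of vertices of a finite connected graph, the remaining heights satisfy the FKG inequality, and they are stochastically increasing in the given values. We call the second property \emph{monotonicity}.

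The next two propositions are our main inputs. Let
\[
\Er(a):=\sum_ea_e^4+\|\nabla a\|^2,\qquad\text{where }\ \|\nabla a\|^2:=\|\nabla a_1\|^2+\|\nabla a_2\|^2 .
\]
Note that $\Er(a+a')\le8\Er(a)+8\Er(a')$.

\begin{proposition}\label{prop:exp}
For any $\epsilon>0$ and $\kappa<\lambda$ there is a constant $C$ such that, for every finite $\Omega$ and every finitely supported $a$ with $\|a\|_\infty\le\kappa$,
\[
\log\E_\Omega\big[e^{\langle a,\nabla h\rangle}\big]\le\frac{\sigma^2+\epsilon}2\|a\|^2+C\,\Er(a).
\]
\end{proposition}

\begin{proposition}\label{prop:var}
As $N\to\infty$, $\E_N[h(0)^2]\ge(v-o(1))\log N$.
\end{proposition}

\subsection{Regularization}

Let $\psi\ge0$ be the potential kernel of $\Z^2$, normalized so that $\psi(0)=0$ and $\Delta\psi=\delta_0$, where $\Delta u(x)=\sum_{|y-x|=1}(u(y)-u(x))$. By \cite[Theorem 4.4.4]{LL},
\begin{equation}\label{psi}
\psi(x)=\tfrac1{2\pi}\log|x|+c_0+O(|x|^{-2}).
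\end{equation}
Set $\psi_1:=\psi$ and, for large $r$, $\psi_r:=\max\{\psi,\frac1{2\pi}\log r+c_0\}$. Every radius below is either equal to $1$ or large. In the second case, $\psi_r$ is constant on $\{|x|\le r-1\}$ and equals $\psi$ on $\{|x|\ge r+1\}$. Hence $\Delta\psi_r$ is a probability measure carried by the points within distance $2$ of the circle of radius $r$.

Define the \emph{circle averages} and the test functions
\[
h_r(x):=\sum_y\Delta\psi_r(y)\,h(x+y),\qquad g^x_{r,R}:=\psi_R(\cdot-x)-\psi_r(\cdot-x).
\]
Then $h_1=h$, the function $g^x_{r,R}$ has finite support, and a summation by parts gives
\begin{equation}\label{incr}
\langle\nabla g^x_{r,R},\nabla h\rangle=h_r(x)-h_R(x).
\end{equation}

\begin{lemma}\label{lem:g}
Let $r_0<\dots<r_k$ and $g=\sum_{j=1}^kt_j\,g^x_{r_{j-1},r_j}$ with $|t_j|\le t$. Then $\|\nabla g\|_\infty\le t/4$ and, with constants depending only on $k$ and $t$,
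\[
|\nabla g(y)|\le\frac C{r_0+|y-x|},\qquad\|\nabla g\|^2=\frac1{2\pi}\sum_{j=1}^kt_j^2\log\frac{r_j}{r_{j-1}}+O(1),\qquad\Er(\nabla g)\le C .
\]
\end{lemma}

\begin{proof}
Take $x=0$. The function $\nabla_i\psi$ is harmonic outside $\{0,-e_i\}$, equals $\pm1/4$ at these two points, and vanishes at infinity. Hence $\|\nabla\psi\|_\infty=1/4$. Since $g$ is a $t$-Lipschitz function of $\psi$, the first claim follows.

By \eqref{psi}, $\nabla_i\psi(y)=y_i/(2\pi|y|^2)+O(|y|^{-2})$, and the second differences of $\psi$ are $O(|y|^{-2})$. At distance more than $5$ from the circles $\{|y|=r_j\}$, the field $\nabla g$ equals $-t_j\nabla\psi$ in the $j$-th annulus and vanishes elsewhere. There are $O(r_j)$ sites within distance $5$ of the $j$-th circle, and $|\nabla g|=O(1/r_j)$ there. The three estimates follow by summation.
\end{proof}

\subsection{Gaussian peaks}

A site $x$ is \emph{even} if $x_1+x_2$ is even.

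\begin{proposition}\label{prop:peaks}
Let $0<\gamma<4\lambda$ be such that $b:=\gamma^2v/2<2$, and let $\epsilon>0$. With high probability, there are at least $N^{2-b-\epsilon}$ even sites $x\in\Lambda_N$ such that $h(y)\ge(\gamma v-\epsilon)\log N$ whenever $|y-x|\le1$.
\end{proposition}

We fix a small $\alpha>0$, and then $k\in\mathbb N$ and a small $\delta>0$ such that
\begin{equation}\label{param}
4/k+6\gamma\delta<2\alpha .
\end{equation}
Let $n=\lfloor N^{1-\alpha}\rfloor$ and $r_j=n^{j/k}$ for $0\le j\le k$. Set
\[
X_j(x):=h_{r_{j-1}}(x)-h_{r_j}(x),\qquad Y(x):=\sum_{j=1}^kX_j(x)=h(x)-h_n(x).
\]
By \eqref{incr}, Lemma~\ref{lem:g} and Proposition~\ref{prop:exp}, for fixed $t_1,\dots,t_k\in(-4\lambda,4\lambda)$ and uniformly in $\Omega$ and $x$,
\begin{equation}\label{joint}
\E_\Omega\Big[\exp\sum_jt_jX_j(x)\Big]\le n^{\frac v{2k}\sum_jt_j^2+o(1)} .
\end{equation}

Let $B_1,\dots,B_M$ be those boxes $z+\Lambda_{3n}$, $z\in8n\Z^2$, which lie in $\Lambda_N$. Then $M\asymp N^{2\alpha}$. Let $D_i$ be the set of even sites in the translate of $\Lambda_n$ concentric with $B_i$, and let $D=\bigcup_iD_i$. For $x\in D_i$, the variables $X_j(x)$ depend only on the heights in $B_i$.

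Let $\G$ be the $\sigma$-algebra generated by $J$ and by the heights outside $\bigcup_iB_i$. Given $\G$, the fields $h\1_{B_i}$ are independent. Expanding the squares on the edges leaving $B_i$ shows that the conditional law of $h\1_{B_i}$ is an exponential tilt of $\P_{B_i,J}$ by a linear function.

\begin{lemma}\label{lem:cond}
For any $\epsilon'>0$, uniformly in $x\in D$,
\[
\P_N\Big[\E_N[e^{\gamma Y(x)}\mid\G]\ge n^{b-\epsilon'}\Big]\to1 .
\]
\end{lemma}

\begin{proof}
Let $B$ be the box containing $x$, and write $Y=Y(x)$ and $\Gamma(J):=\E_{B,J}[Y^2]$. By Lemma~\ref{lem:comp}(i), the second derivative of $t\mapsto\log\E_N[e^{tY}\mid\G]$ is at least $\Gamma$. Therefore
\begin{equation}\label{cond}
\log\E_N[e^{\gamma Y}\mid\G]\ge\gamma\,\E_N[Y\mid\G]+\gamma^2\Gamma/2 .
\end{equation}
The first term is $O(\sqrt{\log n})$ in $L^2$, by Lemma~\ref{lem:comp}(iv).

We first study $\zeta:=\Gamma/\log n-v$ under $\P_B$. Under this measure, $h_n(x)=h_n(x)-h_{8n}(x)$ is bounded in $L^2$. Also $\E_B[h(x)^2]\ge\E_n[h(0)^2]$, by Lemma~\ref{lem:comp}(iii). Since $\E_B[\Gamma]=\E_B[Y^2]$, Proposition~\ref{prop:var} gives $\E_B[\zeta]\ge-o(1)$.

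On the other hand, by Lemma~\ref{lem:comp}(i) and \eqref{joint},
\[
\E_B[e^{\gamma^2\Gamma/2}]\le\E_B[e^{\gamma Y}]\le n^{b+o(1)} .
\]
Thus $\E_B[n^{\gamma^2\zeta_+/2}]\le1+n^{o(1)}$, and $\E_B[\zeta_+]\to0$ by Jensen's inequality. It follows that $\E_B|\zeta|\to0$.

For $c>0$, the event $\{\zeta<-c\}$ is increasing in $J$, by Lemma~\ref{lem:comp}(ii). By (iii), $\P_N[\zeta<-c]\le\P_B[\zeta<-c]\to0$. Together with \eqref{cond}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:peaks}]
For $x\in D$, let $G_x$ be the event that
\[
\Big|X_j(x)-\frac{\gamma v}k\log n\Big|\le\frac\delta k\log n\quad\text{for }1\le j\le k,
\]
and that $|\nabla_eh|\le\delta\log n$ on the four edges $e$ at $x$. Let $Z_i=\sum_{x\in D_i}\1_{G_x}$ and $Z=\sum_iZ_i$.

\emph{First moment.} Choose $\tau>0$ with $\gamma+4\tau<4\lambda$ and $\tau v\le\delta$. By \eqref{joint},
\[
\E_N\Big[e^{\gamma Y(x)\pm\tau(X_j(x)-\frac{\gamma v}k\log n)}\Big]\le n^{b+\frac{\tau^2v}{2k}+o(1)} .
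\]
Proposition~\ref{prop:exp} applied to $a=\gamma\nabla g^x_{1,n}\pm\tau\1_e$ gives $\E_N[e^{\gamma Y(x)\pm\tau\nabla_eh}]\le n^{b+o(1)}$. By Markov's inequality, there is $c>0$ such that for large $N$,
\[
\E_N\big[e^{\gamma Y(x)}\1_{G_x^c}\big]\le n^{b-c} .
\]
Hence $\E_N[e^{\gamma Y(x)}\1_{G_x^c}\mid\G]\le n^{b-c/2}$ with probability at least $1-n^{-c/2}$.

On $G_x$ we have $e^{\gamma Y(x)}\le n^{2b+\gamma\delta}$. Lemma~\ref{lem:cond} with $\epsilon'<\min(c/2,\gamma\delta)$ then shows that $\P_N[G_x\mid\G]\ge n^{-b-2\gamma\delta}$ with probability $1-o(1)$, uniformly in $x$. By Markov's inequality, with high probability this bound holds for at least half of the sites of $D$. As $|D_i|\ge2n^2$, we obtain with high probability
\begin{equation}\label{first}
\E_N[Z\mid\G]\ge z_N:=Mn^{2-b-2\gamma\delta}.
\end{equation}

\emph{Second moment.} For $x,y\in D_i$, let $j\in\{1,\dots,k\}$ be the least index such that $|x-y|\le3r_j$. Let $l=(j-2)_+$ and
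\[
a=\gamma\nabla g^x_{1,n}+\gamma\nabla g^y_{1,r_l}.
\]
The second term vanishes if $l=0$. If $l\ge1$, then $|x-y|>3r_{l+1}$. In that case the first term is $O(1/r_{l+1})$ on the support of the second, and the second has $\ell^1$ norm $O(r_l)$. So in both cases
\[
\|a\|_\infty\le\frac\gamma4+o(1),\qquad\|a\|^2=\frac{\gamma^2}{2\pi}\Big(1+\frac lk\Big)\log n+O(1),\qquad\Er(a)=O(1).
\]
On $G_x\cap G_y$ we have $\langle a,\nabla h\rangle\ge(2b-\gamma\delta)(1+l/k)\log n$. Proposition~\ref{prop:exp} yields
\[
\P_N[G_x\cap G_y]\le n^{-b(1+l/k)+2\gamma\delta+o(1)} .
\]
There are $O(n^{2+2j/k})$ pairs with a given $j$. Since $b<2$, we have $2j/k-bl/k\le2-b+4/k$, so that
\[
\E_N[Z_i^2]\le n^{2(2-b)+4/k+2\gamma\delta+o(1)} .
\]
The $Z_i$ are independent given $\G$. Hence, by \eqref{param},
\[
z_N^{-2}\,\E_N\big[(Z-\E_N[Z\mid\G])^2\big]\le M^{-1}n^{4/k+6\gamma\delta+o(1)}\to0 .
\]
With \eqref{first}, this shows that $Z\ge z_N/2\ge cN^{2-b-2\gamma\delta}$ with high probability.

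\emph{The large scales.} Under $\P_N$, we have $h_n(x)=h_n(x)-h_{3N}(x)$ for $x\in\Lambda_N$. Since $\|\nabla g^x_{n,3N}\|_\infty=O(1/n)$, Proposition~\ref{prop:exp} gives $\E_N[e^{-h_n(x)/\sqrt\alpha}]\le N^{v/2+o(1)}$. By a union bound, $\min_{\Lambda_N}h_n\ge-(3+v)\sqrt\alpha\log N$ with high probability.

On this event, if $G_x$ holds and $|y-x|\le1$, then
\[
h(y)\ge(\gamma v-2\delta)\log n-(3+v)\sqrt\alpha\log N .
\]
It remains to take $\alpha$, and then $\delta$ and $1/k$, small enough.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:LB}}

Suppose first that $v>0$ and $\theta<4\lambda v$. This is always the case if $\lambda=\infty$, since $m_*>0$ then forces $v>0$. Here $I(\theta)=\theta^2/2v<2$. The claim follows from Proposition~\ref{prop:peaks}, with $\gamma$ slightly larger than $\theta/v$ and a small $\epsilon<\gamma v-\theta$.

Suppose now that $\lambda<\infty$ and $\theta\ge4\lambda v$. Then $I(\theta)=4\lambda\theta-8\lambda^2v\ge8\lambda^2v$. Thus $8\lambda^2v<2$, and Proposition~\ref{prop:peaks} applies to every $0<\gamma<4\lambda$.

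Let $m=\lceil(\gamma v-\epsilon)\log N\rceil$, and let $S$ be the set of even sites of $\Lambda_N$ whose four neighbours have height at least $m$. This set is determined by the odd heights, and $|S|\ge N^{2-b-\epsilon}$ with high probability. Given the odd heights, the even ones are independent. By monotonicity, for $x\in S$ the variable $h(x)-m$ dominates the law on $\Z$ proportional to $e^{-4V}$. As $V(j)\le\lambda j$ for $j\ge0$, each $x\in S$ belongs to $\T_N^\theta$ with conditional probability at least $cN^{-4\lambda(\theta-\gamma v+\epsilon)}$.

With high probability, the conditional law of $|\T_N^\theta|$ therefore dominates a binomial law with mean at least
\[
cN^{2-\gamma^2v/2-\epsilon-4\lambda(\theta-\gamma v+\epsilon)} .
\]
The exponent tends to $2-I(\theta)>0$ as $\gamma\uparrow4\lambda$ and $\epsilon\downarrow0$. Chebyshev's inequality completes the proof. \qed

\section{Proof of the upper bound}\label{sect:UB}

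\begin{proposition}\label{prop:UB}
For any $0\le\gamma<4\lambda$, uniformly in $x\in\Lambda_N$,
\begin{equation}\label{onepoint}
\E_N[e^{\gamma h(x)}]\le N^{\gamma^2v/2+o(1)} .
\end{equation}
Consequently, $\E_N|\T_N^\theta|\le N^{2-\gamma\theta+\gamma^2v/2+o(1)}$ for any $\theta>0$.
\end{proposition}

\begin{proof}
For large $N$, the average $h_{3N}(x)$ involves only sites outside $\Lambda_N$. So $h(x)=\langle\nabla g^x_{1,3N},\nabla h\rangle$ by \eqref{incr}. Now \eqref{onepoint} follows from Lemma~\ref{lem:g} and Proposition~\ref{prop:exp}. The second bound follows from Markov's inequality.
\end{proof}

\section{Thick points and the SOS constant}\label{sect:TP}

\begin{proof}[Proof of Theorems~\ref{thm:max} and~\ref{thm:TP}]
Optimizing over $\gamma$ in Proposition~\ref{prop:UB} gives the upper bound of Theorem~\ref{thm:TP}. It also shows that $\T_N^\theta$ is empty with high probability when $\theta>m_*$. Proposition~\ref{prop:LB} gives the lower bound of Theorem~\ref{thm:TP}, and that of Theorem~\ref{thm:max} when $m_*>0$. If $m_*=0$, we use that $\max h\ge h(0)$ and that $\E_N[h(0)^2]=O(\log N)$.
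\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1pt}]
By symmetry, assume that $\gamma>0$. Lemma~\ref{lem:comp}(i) and Jensen's inequality in $J$ give $\log\E_N[e^{\gamma h(0)}]\ge\gamma^2\E_N[h(0)^2]/2$. Both claims now follow from \eqref{onepoint} and Proposition~\ref{prop:var}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SOS}]
The function $2/\gamma+\gamma v/2$ decreases strictly up to $\gamma=2/\sqrt v$, and its infimum over $\gamma>0$ is $\sqrt{2\sigma^2/\pi}$. So it is enough to prove that $4\beta<2/\sqrt v$ for the SOS model, that is $\beta^2\sigma^2<\pi/2$. We show that $\beta^2\sigma^2\le7/5$.

Colour the faces of $\Z^2$ as a chessboard. The edges of $\Lambda_N$ split into the boundaries of $2N^2$ black faces and $O(N)$ single edges. The sum of the horizontal gradients is $(2N+1)(H^{\rm right}-H^{\rm left})$. By Lemma~\ref{lem:comp}(iii), its variance can only increase if these pieces are made independent.

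The four cyclic increments $\eta_1,\dots,\eta_4$ around an isolated face are exchangeable and sum to zero. Hence
\[
\sigma^2\le\tfrac12\E[(\eta_1-\eta_3)^2]=\tfrac43\E[\eta_1^2]=\E[(\eta_1+\eta_2)^2].
\]
With $c=\coth\beta$, we have $\sum_je^{-\beta|j|-\beta|n-j|}=(|n|+c)e^{-\beta|n|}$. So the law of $\eta_1+\eta_2$ is proportional to $(|n|+c)^2e^{-2\beta|n|}$. The sums $s_i=\sum_n|n|^ie^{-2\beta|n|}$ satisfy $s_0=c$ and $s_{i+1}=\frac{c^2-1}2\partial_cs_i$. With $y=\sinh^2\beta$, this gives
\[
\sigma^2\le\frac{s_4+2cs_3+c^2s_2}{s_2+2cs_1+c^2s_0}=(c^2-1)\frac{7c^2-3}{5c^2-3}=\frac7{5y}+\frac6{5(5+2y)} .
\]
The right-hand side is at most $7/(5\beta^2)$ if and only if $6\beta^2y\le7z(5+2y)$, where $z=y-\beta^2$. Since $z\ge\beta^4/3$, we have $6\beta^2y=6\beta^4+6\beta^2z\le18z+6yz$, and this condition holds.
\end{proof}

\section{Gaussian approximation}\label{sect:gauss}

In this section we prove Proposition~\ref{prop:exp}. We cut the lattice into independent blocks of a large fixed size. On most blocks the edge field is small and nearly constant, so that only the variance of a linear tilt matters.

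\subsection{Proof of Lemma~\ref{lem:comp}}

This lemma is essentially contained in \cite{RSD,AHPS}, and we recall the argument. By \cite[Theorem 2.1]{RSD}, for any lattice $L$ in a Euclidean space, the Gaussian mass $\varrho(A)=\sum_{u\in A}e^{-|u|^2/2}$ satisfies
\[
\varrho(L+x)^2\varrho(L+y)^2\le\varrho(L)^2\varrho(L+x+y)\varrho(L+x-y).
\]
Consider the centered Gaussian law on $L=W\cap\Z^U$ associated with any positive definite quadratic form, and let $F(a)=\log\E[e^{\langle a,\eta\rangle}]$. After completing the square, the inequality reads
\[
F(a'+a)+F(a'-a)\ge2F(a')+2F(a).
\]
Expanding to second order in $a$ proves (i).

Now add $t\langle a',\eta\rangle^2/2$ to the energy. If $\widetilde\E$ denotes the law tilted by $e^{\langle a,\eta\rangle}$, then by (i),
\[
\partial_tF(a)=-\tfrac12\big(\widetilde\E[\langle a',\eta\rangle^2]-\E[\langle a',\eta\rangle^2]\big)\le0 .
\]
Taking $a'=\1_e$ gives the monotonicity in $J$. Letting $t\to\infty$ replaces $W$ by $W\cap(a')^\perp$, which gives the monotonicity in $W$. Second moments are obtained by letting $a\to0$. This proves (ii).

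Under $\P_W$, the density of $J$ with respect to $\mu^{\otimes U}$ is proportional to the partition function $Z_W(J)$, and $\partial_{J_e}\log Z_W=-\frac12\E_{W,J}[\eta_e^2]$. By (ii), $\log Z_W$ has non-negative mixed derivatives, so $J$ satisfies the FKG inequality \cite{Preston}. Again by (ii), $Z_{W'}/Z_W$ is non-decreasing in $J$. This gives the stochastic domination, and the rest of (iii) follows from (ii).

Finally, for $W=\R^U$ the $\eta_e$ are independent and symmetric, with $\E[e^{t\eta_e}]<\infty$ for $|t|<\lambda$. By (iii), $\E_W[e^{\pm cX/\|a\|}]\le C$ for every $W$, which implies (iv). \qed

\subsection{The effective temperature}

For a finite edge set $U$, let
\[
Q_U(a):=\E_U^\f[\langle a,\nabla h\rangle_U^2],\qquad F_U(a):=\log\E_U^\f[e^{\langle a,\nabla h\rangle_U}],
\]
where the subscript $U$ restricts the sum to $U$. We identify a subset of the plane with the set of edges that it contains. By Lemma~\ref{lem:comp}, $Q_U(a)\le C\|a\|_U^2$, and $F_U$ is finite on $\{\|a\|_\infty<\lambda\}$. For any partition $U=\bigsqcup U_i$, the same lemma gives the \emph{cutting inequalities}
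\begin{equation}\label{cut}
Q_U(a)\le\sum_iQ_{U_i}(a),\qquad F_U(a)\le\sum_iF_{U_i}(a).
\end{equation}

Let $K_\ell$ be the set of the $2\ell^2$ edges $(x,x+e_i)$ with $x\in[0,\ell)^2$. Its translates by $\ell\Z^2$ are called $\ell$-\emph{blocks}. They partition the edges of $\Z^2$. We view $p\in\R^2$ as a constant edge field.

\begin{lemma}\label{lem:sigma}
The limit \eqref{sigma} exists. If $U_R=K_R$, or if $U_R=RD$ for a fixed rectangle $D$ of any orientation, then for every $p\in\R^2$, as $R\to\infty$,
\[
Q_{U_R}(p)=\sigma^2\|p\|^2_{U_R}+o(R^2).
\]
\end{lemma}

\begin{proof}
Let $q(p)=\inf_\ell\ell^{-2}Q_{K_\ell}(p)$. For fixed $\ell$, we can cut $U_R$ into $\ell$-blocks and $O(R)$ single edges. Hence $Q_{U_R}(p)\le q(p)|U_R|/2+o(R^2)$.

Enclose $U_R$ in a translate $K$ of some $K_{R'}$ with $R'=O(R)$. The same upper bound holds for $K\setminus U_R$, while
\[
q(p)|K|/2\le Q_K(p)\le Q_{U_R}(p)+Q_{K\setminus U_R}(p).
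\]
Thus $Q_{U_R}(p)=q(p)|U_R|/2+o(R^2)$. In particular, $q(p)=\lim(2N+1)^{-2}Q_{\Lambda_N}(p)$. This is a quadratic form with the symmetries of the square, so $q(p)=q(e_1)|p|^2$. The number $q(e_1)$ is the limit \eqref{sigma}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:exp}}

By Lemma~\ref{lem:sigma}, we can fix $\ell$ such that $Q_K(p)\le(\sigma^2+\epsilon/2)\|p\|_K^2$ for every $\ell$-block $K$ and every $p\in\R^2$. Let $p$ be the mean of $a$ on $K$. Then $\|p\|_K\le\|a\|_K$, and $\|a-p\|_K\le C\|\nabla a\|_K$ by the Poincar\'e inequality. Since $\sqrt{Q_K(a)}\le\sqrt{Q_K(p)}+C\|a-p\|_K$, we obtain
\begin{equation}\label{block}
Q_K(a)\le(\sigma^2+\epsilon)\|a\|_K^2+C\|\nabla a\|_K^2 .
\end{equation}
The function $F_K$ is even, and it is smooth near the compact set $\{\|a\|_\infty\le\kappa\}$ of $\R^K$. On this set, Taylor's formula gives $F_K(a)\le\frac12Q_K(a)+C\sum_{e\in K}a_e^4$.

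Let $U$ be a finite union of blocks which contains the support of $a$ and all edges touching $\Omega$. By Lemma~\ref{lem:comp}(iii) and \eqref{cut},
\[
\log\E_\Omega[e^{\langle a,\nabla h\rangle}]\le F_U(a)\le\sum_KF_K(a).
\]
Summing the previous bounds over $K$ completes the proof. \qed

\section{Variance asymptotics}\label{sect:var}

It remains to prove Proposition~\ref{prop:var}. By Lemma~\ref{lem:sigma}, cutting into large blocks loses nothing for affine test functions. We first extend this to a test function with compact support, then to the logarithm, and finally to zero boundary conditions.

\subsection{Reflections}

Let $\Ra_U(u):=Q_U(\nabla u)/\|\nabla u\|_U^2$. By \eqref{cut}, this ratio does not decrease when we remove from $U$ edges on which $\nabla u=0$. We call this operation \emph{trimming}. The next lemma is a form of reflection positivity \cite{FILS}.

\begin{lemma}\label{lem:RP}
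Let $t$ be one of the functions $x_1$, $x_2$, $x_1\pm x_2$. Let $c\in\Z$ and let $\Theta$ be the reflection in the line $\{t=c\}$. Suppose that $U$ is connected and $\Theta$-invariant, and that $u$ vanishes on $\{t\le c\}$ or on $\{t\ge c\}$. Then
\[
Q_U\big(\nabla(u-u\circ\Theta)\big)\le2Q_U(\nabla u)\le Q_U\big(\nabla(u+u\circ\Theta)\big),
\]
and $\|\nabla(u\pm u\circ\Theta)\|_U^2=2\|\nabla u\|_U^2$. In particular, $\Ra_U(u-u\circ\Theta)\le\Ra_U(u)\le\Ra_U(u+u\circ\Theta)$.
\end{lemma}

\begin{proof}
No edge joins the two open half-planes, so $\nabla u$ and $\nabla(u\circ\Theta)$ have disjoint supports. Normalize $h$ at a vertex of the line. Given the heights on the line, $\langle\nabla u,\nabla h\rangle_U$ and $\langle\nabla(u\circ\Theta),\nabla h\rangle_U$ are independent and identically distributed. They therefore have the same variance and a non-negative covariance.
\end{proof}

For a finitely supported $a$, let $Q_\infty(a):=\inf Q_U(a)$, where $U$ runs over the finite sets containing the support of $a$. By \eqref{cut}, $Q_\infty(a)$ is the decreasing limit of $Q_U(a)$ as $U$ exhausts the lattice. Let
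\[
P_r(x):=\big(\min\{x_1,x_2,r-x_1,r-x_2\}\big)_+
\]
be the pyramid over the square $[0,r]^2$.

\begin{proposition}\label{prop:pyr}
As $r\to\infty$ along powers of $2$, $Q_\infty(\nabla P_r)\ge(\sigma^2-o(1))\|\nabla P_r\|^2$.
\end{proposition}

\begin{proof}
Choose a power of two $R=R(r)\ge r$ so large that
\begin{equation}\label{chooseR}
\Ra_{[-R,R+r]^2}(P_r)\le Q_\infty(\nabla P_r)/\|\nabla P_r\|^2+1/r .
\end{equation}
We have no control on $R/r$. So we allow ourselves only a bounded number of approximate steps, all at scale $R$. The passage between the scales $R$ and $r$ uses exact inequalities.

\emph{Step 1: sharp functions.} A family of functions $u:\R^2\to\R$, indexed by $r$, is \emph{admissible} if it is uniformly Lipschitz and if $u$ is affine on each triangle cut out by the lines $x_1,x_2,x_1\pm x_2\in r\Z$. Let
\[
d_U(u):=\sigma^2\|\nabla u\|_U^2-Q_U(\nabla u).
\]
Suppose that $u$ is admissible and that $U=RD$ or $U=RD\setminus RD'$, for fixed rectangles $D'\subset D$. For fixed $\ell$, all but $O(R^2/r)$ edges of $U$ lie in $\ell$-blocks which are contained in $U$ and on which $\nabla u$ is constant. Using \eqref{cut} and Lemma~\ref{lem:sigma}, and then letting $\ell\to\infty$, we get
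\begin{equation}\label{defect}
d_U(u)\ge-o(R^2).
\end{equation}

We say that an admissible $u$ is \emph{sharp in $D$} if $d_{RD}(u)=o(R^2)$, and that it is \emph{sharp} if this holds for every rectangle $D$. Affine functions of fixed slope are sharp, by Lemma~\ref{lem:sigma}. The bound \eqref{defect} gives three rules.
\begin{enumerate}
\item[(a)] If $u$ is sharp in $D$, then it is sharp in any $D'\subset D$. Indeed, $d_{RD}\ge d_{RD'}+d_{RD\setminus RD'}$ by \eqref{cut}.
\item[(b)] Sharp functions form a vector space, since $d_U(u+u')+d_U(u-u')=2d_U(u)+2d_U(u')$.
\item[(c)] Let $t$ be as in Lemma~\ref{lem:RP} and fix $c\in\Z$. If $u$ is sharp and odd under the reflection in $\{t=cR\}$, then $u\1_{\{t\ge cR\}}$ is sharp. Indeed, Lemma~\ref{lem:RP} gives $2d_{RD}(u\1_{\{t\ge cR\}})\le d_{RD}(u)$ for arbitrarily large symmetric squares $D$, and we apply (a).
\end{enumerate}

\emph{Step 2: diagonal waves.} Let $w(t)=\operatorname{dist}(t,2r\Z)$ and $t=x_1+x_2$. We claim that $w(t)$ is sharp.

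Fix a power of two $A\ge4$ and let $L=AR$. Write
\[
U[c,c']=\{c\le t\le c',\ |x_1-x_2|\le L\},\qquad\rho_l=t_+-(t-l)_+ .
\]
By (b) and (c), the ramp $\rho_L$ is sharp, so that $\Ra_{U[-L,2L]}(\rho_L)\to\sigma^2$.

Let $l$ be a power of two with $r\le l\le L/2$, and let $\Theta$ be the reflection in $\{t=l\}$. The function $u=\rho_l-l$ vanishes on $\{t\ge l\}$, and $u-u\circ\Theta=\rho_{2l}-l$. By Lemma~\ref{lem:RP} and trimming,
\begin{equation}\label{down}
\Ra_{U[-L,L+2l]}(\rho_{2l})\le\Ra_{U[-L,L+2l]}(\rho_l)\le\Ra_{U[-L,L+l]}(\rho_l).
\end{equation}
Next, let $w_l=w\circ\rho_l$. The function $u=w_l-w(l)$ vanishes on $\{t\ge l\}$. Since $w$ is even about $l$, we have $u+u\circ\Theta=w_{2l}-w(l)$. By trimming and Lemma~\ref{lem:RP},
\begin{equation}\label{up}
\Ra_{U[l-L,L]}(w_l)\le\Ra_{U[2l-L,L]}(w_l)\le\Ra_{U[2l-L,L]}(w_{2l}).
\end{equation}

We apply \eqref{down} from $l=L/2$ down to $l=r$ and trim to $U[r-L,L]$. As $\rho_r=w_r$, we can then apply \eqref{up} from $l=r$ up to $l=L/2$. The result is
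\[
\Ra_{U[0,L]}(w(t))\ge\Ra_{U[-L,2L]}(\rho_L)=\sigma^2-o(1).
\]
By periodicity, the same bound holds in $U[-L/2,L/2]$. Since $A$ is arbitrary, the claim follows from (a). By symmetry, $w(x_1-x_2)$ is also sharp.

\emph{Step 3: a single pyramid.} By (b), the function
\[
u=\tfrac12\big(w(x_1+x_2)-w(x_1-x_2)\big)
\]
is sharp. It is odd under the reflection in each line $x_i\in r\Z$, and it equals $P_r$ on $[0,r]^2$. Let $u_{l,l'}=u\1_{[0,l]\times[0,l']}$.

By (c) and (b), the function $u\1_{\{x_1\ge0\}}-u\1_{\{x_1\ge R\}}$ is sharp. Repeating this in the variable $x_2$ shows that $u_{R,R}$ is sharp. Hence $\Ra_{[-R,2R]^2}(u_{R,R})\to\sigma^2$.

For $l\in r\mathbb N$, we have $u_{2l,l'}=u_{l,l'}-u_{l,l'}\circ\Theta$, where $\Theta$ is the reflection in $\{x_1=l\}$. As in \eqref{down}, the quantity
\[
\Ra_{[-R,R+l]\times[-R,R+l']}(u_{l,l'})
\]
therefore does not decrease when $l$ is halved, from $R$ down to $r$. The same holds for $l'$. We conclude that $\Ra_{[-R,R+r]^2}(P_r)\ge\sigma^2-o(1)$, and \eqref{chooseR} completes the proof.
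\end{proof}

\subsection{The free box}

Let $H$ be the average of $h$ over the bottom row of $\Lambda_N$.

\begin{lemma}\label{lem:free}
As $N\to\infty$, $\E_N^\f[(h(0)-H)^2]\ge(v-o(1))\log N$.
\end{lemma}

\begin{proof}
The quadratic form $Q_\infty$ is non-negative, translation invariant and bounded on $\ell^2$. So it is given by a bounded $2\times2$ Fourier multiplier. It vanishes on the unit circulation around each face. Hence the multiplier is a scalar $s(\xi)$ times the projection on the symbol of $\nabla$, where $s$ is even and $0\le s\le C$.

Explicitly, let $\omega(\xi)=4\sin^2(\xi_1/2)+4\sin^2(\xi_2/2)$. If $\langle a,\nabla h\rangle=\sum_xf(x)h(x)$ for all $h$, then
\begin{equation}\label{spectral}
Q_\infty(a)=\int_{[-\pi,\pi]^2}s(\xi)\frac{|\hat f(\xi)|^2}{\omega(\xi)}\frac{d\xi}{(2\pi)^2}.
\end{equation}
For $a=\nabla u$ we have $\hat f=\omega\hat u$. By \eqref{cut} and \eqref{block}, $Q_\infty(a)\le(\sigma^2+\epsilon)\|a\|^2+C_\epsilon\|\nabla a\|^2$. Thus, for every $\epsilon>0$,
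\begin{equation}\label{sup}
s\le\sigma^2+\epsilon+C_\epsilon\,\omega\qquad\text{almost everywhere.}
\end{equation}

Consider the functions $p_r(\xi)=r^{-4}\omega(\xi/r)|\hat P_r(\xi/r)|^2$ on $[-\pi r,\pi r]^2$. By convergence of Riemann sums, they tend pointwise to $p(\xi)=|\xi|^2|\hat P(\xi)|^2$, where $\hat P$ is the Fourier transform on $\R^2$ of the unit pyramid. By Plancherel's formula,
\[
\int p_r=(2\pi)^2r^{-2}\|\nabla P_r\|^2\to\int p .
\]
So $p_r\to p$ in $L^1$, by Scheff\'e's lemma. Proposition~\ref{prop:pyr} now says that $\liminf\int(s(\xi/r)-\sigma^2)p(\xi)d\xi\ge0$. Together with \eqref{sup}, this gives $\int|s(\xi/r)-\sigma^2|p(\xi)d\xi\to0$.

The function $p$ is real analytic and not identically zero, so it is positive almost everywhere. As $s$ is bounded, it follows that
\begin{equation}\label{shell}
\int_{1/r\le|\xi|\le2/r}|s(\xi)-\sigma^2|\frac{d\xi}{|\xi|^2}\to0\qquad\text{as $r\to\infty$ along powers of }2 .
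\end{equation}

Let $f$ be $\delta_0$ minus the uniform measure on the bottom row of $\Lambda_N$. Then $|\hat f|^2/\omega\le C\min(|\xi|^{-2},N^2)$. Summing \eqref{shell} over dyadic shells, we see that replacing $s$ by $\sigma^2$ in \eqref{spectral} changes the integral by $o(\log N)$. Finally, by \eqref{psi},
\[
\int\frac{|\hat f|^2}\omega\frac{d\xi}{(2\pi)^2}=-\sum_{x,y}f(x)f(y)\psi(x-y)=\frac{\log N}{2\pi}+O(1).
\]
We may choose $a$ supported in $\Lambda_N$, and then $\E_N^\f[(h(0)-H)^2]=Q_{\Lambda_N}(a)\ge Q_\infty(a)$.
\end{proof}

\subsection{A one-arm estimate}

Paths are nearest-neighbour paths in $\Lambda_N$, and $\partial\Lambda_N:=\Lambda_N\setminus\Lambda_{N-1}$. The explorations below are in the spirit of the level set arguments of \cite{Sheffield,Lammers}.

\begin{lemma}\label{lem:arm}
Let $A_t$ be the event that $0$ is joined to $\partial\Lambda_N$ by a path on which $h>H+t$. Then $\P_N^\f[A_t]\le C/t$ for all $N\ge1$ and $t\ge1$.
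\end{lemma}

\begin{proof}
The difference between the averages of $h$ over two rows is $\langle a,\nabla h\rangle$ with $\|a\|\le1$, so it is bounded in $L^2$. The same holds for columns. The mean of the row averages equals the mean of the column averages. Therefore
\begin{equation}\label{rows}
\text{the average over any row or column differs from $H$ by $O(1)$ in $L^2(\P_N^\f)$.}
\end{equation}
We normalize the heights by $h(0,-N)=0$.

\emph{High crossings are unlikely.} Let $\mathcal C_t$ be the event that the left and right sides are joined by a path on which $h\ge H+t$. Reveal the bottom row and set $m=\lceil H+t\rceil$. Then repeatedly reveal all neighbours of the revealed vertices with $h<m$, until nothing new is revealed.

Let $E$ be the event that no revealed vertex of the top row has $h<m$. Any revealed vertex with $h<m$ is joined to the bottom row by a path with $h<m$. By planarity, $\mathcal C_t\subset E$.

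All revealed neighbours of the unrevealed set have $h\ge m$. By monotonicity, given the exploration, the unrevealed heights dominate a field which is symmetric about $m$. So on $E$, the average $H^{\rm top}$ over the top row is at least $m$ with conditional probability at least $1/2$. By \eqref{rows},
\begin{equation}\label{cross}
\P_N^\f[\mathcal C_t]\le2\,\P_N^\f[H^{\rm top}-H\ge t]\le C/t^2 .
\end{equation}

\emph{Two arms make a crossing.} Let $\mathscr A$ be the $\sigma$-algebra generated by the heights on the column $\{x_1=0\}$, and let $H'$ be their average. Let $E_-$ and $E_+$ be the events that $0$ is joined to the left side, respectively to the right side, by a path on which $h\ge H'+t$.

Given $\mathscr A$, both events are increasing. They have the same conditional probability, because the reflection $x_1\mapsto-x_1$ fixes the column pointwise. By the Jensen and FKG inequalities, and then by \eqref{cross} and \eqref{rows},
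\[
\P_N^\f[E_\pm]^2\le\P_N^\f[E_-\cap E_+]\le\P_N^\f[\mathcal C_{t/2}]+\P_N^\f[H-H'>t/2]\le C/t^2 .
\]
By rotation, the same bound holds for arms to the top and bottom sides, with $H'$ replaced by the average over the row $\{x_2=0\}$. A union bound and \eqref{rows} give the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:var}}

Fix $t\ge1$ and work under $\P_N^\f$, normalized as above. Reveal $\partial\Lambda_N$ and set $m=\lfloor H+t\rfloor$, so that $H\le m\le H+t$. Then repeatedly reveal all neighbours of the revealed vertices with $h>m$. Let $\Omega\subset\Lambda_{N-1}$ be the set of vertices which are never revealed. All revealed neighbours of $\Omega$ have $h\le m$.

If $0\notin\Omega$ and $h(0)>m$, then $A_t$ occurs. If $0\in\Omega$, then by monotonicity the conditional law of $h(0)-m$ is dominated by the law of $h(0)$ under $\P_\Omega$. By symmetry and Lemma~\ref{lem:comp}(iii),
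\[
\E_\Omega[h(0)_+^2]=\tfrac12\E_\Omega[h(0)^2]\le\tfrac12\E_N[h(0)^2].
\]
Combining the two cases, we obtain
\begin{equation}\label{last}
\E_N^\f\big[(h(0)-H-t)_+^2\big]\le\tfrac12\E_N[h(0)^2]+\E_N^\f\big[(h(0)-H)^2\1_{A_t}\big].
\end{equation}

Effective resistances in $\Lambda_N$ are $O(\log N)$. So $h(0)-H=\langle a,\nabla h\rangle$ for some $a$ supported in $\Lambda_N$ with $\|a\|^2=O(\log N)$. By the Cauchy--Schwarz inequality, Lemma~\ref{lem:comp}(iv) and Lemma~\ref{lem:arm}, the last term of \eqref{last} is at most $Ct^{-1/2}\log N$.

The variable $h(0)-H$ is symmetric. By Lemma~\ref{lem:free}, the left-hand side of \eqref{last} is thus at least $(v/2-o(1))\log N$. Hence
\[
\liminf_{N\to\infty}\frac{\E_N[h(0)^2]}{\log N}\ge v-Ct^{-1/2},
\]
with $C$ independent of $t$. Letting $t\to\infty$ completes the proof. \qed

\begin{thebibliography}{99}
\small
\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled, J. Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.
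\bibitem{BPR} R. Bauerschmidt, J. Park, P.-F. Rodriguez. The discrete Gaussian model, I and II. \emph{Ann. Probab.} 52 (2024), 1253--1359 and 1360--1398.
\bibitem{BW} D. Belius, W. Wu. Maximum of the Ginzburg--Landau fields. \emph{Ann. Probab.} 48 (2020).
\bibitem{Ber} N. Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.} 22 (2017).
\bibitem{BH} M. Biskup, H. Huang. A limit law for the maximum of subcritical DG-model on a hierarchical lattice. arXiv:2309.09389.
\bibitem{BDG} E. Bolthausen, J.-D. Deuschel, G. Giacomin. Entropic repulsion and the maximum of the two-dimensional harmonic crystal. \emph{Ann. Probab.} 29 (2001).
\bibitem{BDZ} M. Bramson, J. Ding, O. Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{CLMST} P. Caputo, E. Lubetzky, F. Martinelli, A. Sly, F. L. Toninelli. Scaling limit and cube-root fluctuations in SOS surfaces above a wall. \emph{J. Eur. Math. Soc.} 18 (2016).
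\bibitem{Dav} O. Daviaud. Extremes of the discrete two-dimensional Gaussian free field. \emph{Ann. Probab.} 34 (2006).
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb, B. Simon. Phase transitions and reflection positivity, I. \emph{Comm. Math. Phys.} 62 (1978).
\bibitem{FP} J. Fr\"ohlich, Y. M. Park. Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems. \emph{Comm. Math. Phys.} 59 (1978).
\bibitem{FS} J. Fr\"ohlich, T. Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81 (1981).
\bibitem{GS} C. Garban, A. Sep\'ulveda. Quantitative bounds on vortex fluctuations in $2d$ Coulomb gas and maximum of the integer-valued Gaussian free field. arXiv:2012.01400.
\bibitem{Kistler} N. Kistler. Derrida's random energy models. In \emph{Correlated Random Systems: Five Different Methods}, Lecture Notes in Math. 2143, Springer, 2015.
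\bibitem{Lambert} G. Lambert. Maximum of the characteristic polynomial of the Ginibre ensemble. \emph{Comm. Math. Phys.} 378 (2020). arXiv:1902.01983.
\bibitem{LOS} G. Lambert, D. Ostrovsky, N. Simm. Subcritical multiplicative chaos for regularized counting statistics from random matrix theory. \emph{Comm. Math. Phys.} 360 (2018).
\bibitem{Lammers} P. Lammers. A dichotomy theory for the height functions of the BKT transition. arXiv:2211.14365.
\bibitem{LL} G. F. Lawler, V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LMS} E. Lubetzky, F. Martinelli, A. Sly. Harmonic pinnacles in the discrete Gaussian model. \emph{Comm. Math. Phys.} 344 (2016), 673--717.
\bibitem{OAI} OpenAI. BKT universality for height and planar spin fields. Preprint, 24 September 2026, github.com/openai/math.
\bibitem{Park} J. Park. Central limit theorem for multi-point functions of the 2D discrete Gaussian model at high temperature. arXiv preprint, 2022.
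\bibitem{Preston} C. J. Preston. A generalization of the FKG inequalities. \emph{Comm. Math. Phys.} 36 (1974).
\bibitem{RSD} O. Regev, N. Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31 (2017).
\bibitem{Sheffield} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).
\bibitem{Wirth} M. Wirth. Maximum of the integer-valued Gaussian free field. arXiv:1907.08868.
\end{thebibliography}

\end{document}
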